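\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,cite}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\def\e{{\mathrm e}}
\def\eps{\varepsilon}
\def\dif{{\mathrm d}}
\def\<{\langle}
\def\>{\rangle}
\def\mE{{\mathbb E}}
\def\mH{{\mathbb H}}
\def\mM{{\mathbb M}}
\def\mP{{\mathbb P}}
\def\mR{{\mathbb R}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cM{{\mathcal M}}
\def\cR{{\mathcal R}}
\def\sK{{\mathscr K}}
\def\sL{{\mathscr L}}
\def\sP{{\mathscr P}}
\def\TV{{\rm TV}}
\def\geq{\geqslant}
\def\leq{\leqslant}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
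\DeclareMathOperator{\Ent}{Ent}
\allowdisplaybreaks

\begin{document}

\title{Cutoff and Gaussian mixing profile for weakly interacting diffusions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove total variation cutoff for $N$ diffusions on a closed manifold with a smooth mean-field interaction, whenever the McKean--Vlasov limit has a globally attracting and linearly stable equilibrium. No convexity, reversibility or smallness is assumed. The mixing time is
$\frac1{2\lambda}\log N+\frac k\lambda\log\log N+O(1)$,
where $\lambda$ is the smaller of the spectral gaps of the frozen and the linearized generators, and $k$ accounts for Jordan blocks. The empirical measure has its own cutoff, which involves only the linearized generator and can occur strictly earlier. Both results follow from a Gaussian formula for the distance to equilibrium from an arbitrary initial configuration. This formula also holds inside the basin of each linearly stable equilibrium when several equilibria coexist. The proof combines convolution estimates anchored at one equilibrium with a quadratic correction of the product law. As applications, we locate the cutoff of the mean-field $O(n)$ model and of the non-reversible Kuramoto--Sakaguchi model in their entire subcritical regimes.

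\bigskip
\noindent{\bf AMS 2020 Mathematics Subject Classification:} 60J60; 60K35; 82C31

\noindent{\bf Keywords:} Cutoff; mixing time; interacting diffusions; McKean--Vlasov equations; linear stability.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\mM$ be a closed connected Riemannian manifold of dimension $d\geq1$, and consider the particle system
\begin{align}\label{ps}
\dif X^i_t=\frac1N\sum_{j=1}^Nb(X^i_t,X^j_t)\,\dif t+\sqrt2\,\dif W^i_t,\qquad 1\leq i\leq N,
\end{align}
where $b(x,y)\in T_x\mM$ is smooth in $(x,y)$ and the noises are independent. That is, $X_t$ is the diffusion on $\mM^N$ with generator
\[
\sL^N=\sum_{i=1}^N\big(\Delta_i+b_{m_y}(y_i)\cdot\nabla_i\big),\qquad
m_y:=\frac1N\sum_{j=1}^N\delta_{y_j},\qquad b_\mu:=\int b(\cdot,z)\,\mu(\dif z).
\]
We write $P^x_t$ for the law of $X_t$ when $X_0=x$, and $\pi_N$ for the unique invariant measure. As $N\to\infty$, the empirical measure $m_{X_t}$ follows the McKean--Vlasov equation
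\begin{align}\label{mv}
\partial_t\mu_t=\Delta\mu_t-\dv(\mu_tb_{\mu_t}),
\end{align}
see \cite{Sz91}. Noisy coupled oscillators and the Langevin dynamics of mean-field spin systems are the standard examples.

\smallskip
A sequence of Markov processes exhibits {\it cutoff} if its worst-case total variation distance to equilibrium falls from near one to near zero in a time negligible compared with the mixing time \cite{AD}. For spin systems, cutoff is expected to accompany fast mixing. This was formulated as a conjecture for Glauber dynamics by Levin, Luczak and Peres \cite{LLP}, who proved cutoff for the Curie--Weiss model at all supercritical temperatures. The mean-field Potts model was treated in \cite{CDL} and the lattice Ising model in \cite{LS}; see also \cite{BBL}. The problem addressed here is the corresponding one for \eqref{ps}:
\begin{quote}
{\it Does the particle system exhibit cutoff throughout the regime in which \eqref{mv} has a single, stable equilibrium attracting all solutions, and if so, at what time?}
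\end{quote}

For diffusions, cutoff is known for independent coordinates \cite{BLY}, for the Dyson--Ornstein--Uhlenbeck process \cite{BCL}, and for convex models with a rigid spectral gap \cite{CF}. Salez \cite{Sal} proved it for non-negatively curved diffusions whose mixing time is much larger than their relaxation time. These results do not reach non-convex interactions. On a flat torus, for example, only constant potentials are convex. Beyond convexity, logarithmic Sobolev inequalities uniform in $N$ have been established for large classes of reversible systems \cite{DGPS,BBD,Mon}. They bound the mixing time by a multiple of $\log N$, but do not by themselves determine the constant or the window. To our knowledge, cutoff in the whole subcritical regime was open even for the mean-field $XY$ model.

\smallskip
There are three obstacles. The finite-dimensional order parameter used in \cite{LLP,CDL} has no closed dynamics when spins are continuous. Without reversibility, $\pi_N$ is not explicit. Finally, $P^x_t$ and $\pi_N$ stay in general at a positive total variation distance from their product approximations, so propagation of chaos is not precise enough.

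\smallskip
{\bf Main contributions.}
We answer the above question affirmatively, with stability understood as linear stability.

\smallskip
{\it (i) Cutoff with a window of order one.}
Theorem \ref{main1} determines the mixing time up to an additive constant. It is governed by the slower of two one-particle evolutions, namely the diffusion frozen at the equilibrium and the linearization of \eqref{mv}. If the labels of the particles are forgotten, only the second matters. When the gap of the linearization vanishes, mixing takes at least polynomial time (Proposition \ref{slow}).

\smallskip
{\it (ii) The distance from every initial configuration.}
Theorem \ref{main2} identifies the full $N$-particle law up to $o(1)$ in total variation, and expresses its distance to equilibrium through one-particle quantities. Only local stability is needed, so the theorem also describes relaxation to a metastable state. In the globally stable case it identifies $\pi_N$ up to $o(1)$, with or without reversibility.

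\smallskip
{\it (iii) Gradient systems and oscillators.}
For gradient systems with a unique equilibrium, mixing in time $N^{o(1)}$ implies cutoff (Theorem \ref{grad}). Corollary \ref{on} and Theorem \ref{osc} give explicit cutoff times for the $O(n)$ and Kuramoto--Sakaguchi models, and an example with a $\log\log N$ term.

\smallskip
{\it (iv) The method and its sources.}
We start from the anchored principle of Hua, Wang and Xie \cite{HWX}. They prove uniqueness and ergodicity for McKean--Vlasov equations by comparison with the dynamics frozen at one equilibrium. Only the reference semigroup is differentiated, and the feedback through the law becomes a convolution inequality. In Section 3 we apply this to the nonlinear flow, to a tagged particle and to the empirical measure. We avoid their smallness condition by including the linear response in the reference semigroup. Linear stability is used in a similar way in \cite{Cor,DT,CC}, and we regard the estimates of Section 3 as preparatory.

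The main new step, in Section 4, is a one-sided comparison on $\mM^N$. The reference is a product law multiplied by a quadratic weight which is computed at the anchor alone. Quadratic weights appear for path laws in \cite{Sz84}, for mean-field Gibbs measures in \cite{BZ}, and as a refinement of Yau's entropy method \cite{Yau} in \cite{BD}. Comparison with evolving product measures was used to find the mixing profile of an exclusion process in \cite{GJMM}. Our weight need not be uniformly integrable, and we do not prove a functional inequality for it. We use instead a bounded divergence and the Poincar\'e inequality of the product law. For unlabelled particles we also use a bound on permutation mixtures due to Han and Niles-Weed \cite{HN}.

\smallskip
Section 2 contains the statements. Sections 3 and 4 establish the anchored estimates and the approximation of the $N$-particle law. The profile and the cutoff are derived in Section 5, and Section 6 treats the applications.

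\medskip
\noindent{\bf Notations.}
Constants $c,C>0$ never depend on $N$, on time or on the initial configuration, and $u\asymp v$ means $cv\leq u\leq Cv$. Measures are identified with their densities with respect to volume. The distance $\|\cdot\|_\TV$ takes values in $[0,1]$, and $\Ent(P|Q)$ is the relative entropy. For a measure $P$ on $\mM^N$, $\Sym P$ is its average over all permutations of the coordinates.

Let $H^s$ be the Sobolev spaces on $\mM$. We fix an integer $\sigma>d/2+4$ and write $\|\cdot\|$, without subscript, for the norm of $H^{-\sigma}=(H^\sigma)'$. This norm is bounded on the space $\sP(\mM)$ of probability measures and metrizes weak convergence there. For every $n$ we have $\|b_\rho\|_{C^n}\leq C_n\|\rho\|$. Independent sampling shows that
\begin{align}\label{dense}
\min_{x\in\mM^N}\|m_x-\mu\|\leq CN^{-1/2},\qquad\mu\in\sP(\mM).
\end{align}
We put $\sL_\mu:=\Delta+b_\mu\cdot\nabla$. Finally,
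\[
\Psi(R):=\operatorname{erf}\big(\sqrt{R/8}\big),\qquad R\geq0,
\]
is the total variation distance between two normal laws of variance one whose means differ by $\sqrt R$.

\section{Assumptions and main results}

\subsection{Cutoff for labelled and unlabelled particles}
Let $\mu_*\in\sP(\mM)$ be an equilibrium, that is, a stationary solution of \eqref{mv}. It has a smooth positive density. Let $\mH$ be the space of functions in $L^2(\mu_*)$ with mean zero. Its inner product, norm and adjoint are denoted by $\<\cdot,\cdot\>$, $\|\cdot\|_2$ and $\dagger$. The {\it frozen} and the {\it linearized} generators on $\mH$ are
\[
L_0:=\sL_{\mu_*},\qquad L_1:=L_0+B,\qquad
Bf(y):=\int\big(b(x,y)-b_{\mu_*}(x)\big)\cdot\nabla f(x)\,\mu_*(\dif x).
\]
Both have discrete spectrum. For $j=0,1$, let $-\lambda_j$ be the largest real part of an eigenvalue of $L_j$ on $\mH$. We call the eigenvalues with this real part {\it leading}, and let $k_j+1$ be the size of their largest Jordan block. One always has $\lambda_0>0$. Put
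\[
\lambda:=\lambda_0\wedge\lambda_1,\qquad k:=\max\{k_j:\lambda_j=\lambda\}.
\]
Our assumptions involve only the limit equation.

\begin{enumerate}[$(\mathbf{H_1})$]
\item The equilibrium $\mu_*$ is linearly stable: $\lambda_1>0$.
\end{enumerate}
\begin{enumerate}[$(\mathbf{H_2})$]
\item For every $\mu_0\in\sP(\mM)$, the solution of \eqref{mv} converges weakly to $\mu_*$.
\end{enumerate}

Define
\[
{\bf d}_N(t):=\sup_{x\in\mM^N}\|P^x_t-\pi_N\|_\TV,\qquad
\hat{\bf d}_N(t):=\sup_{x\in\mM^N}\|\Sym P^x_t-\pi_N\|_\TV.
\]
Since $\pi_N$ is exchangeable, $\hat{\bf d}_N$ is the distance to equilibrium of the Markov process $m_{X_t}$. Both functions are non-increasing. Let $t_{\rm mix}(\eps)$ and $\hat t_{\rm mix}(\eps)$ be the first times at which they are at most $\eps$.

\begin{theorem}[Cutoff]\label{main1}
Assume $(\mathbf{H_1})$ and $(\mathbf{H_2})$, and set
\[
t_N^*:=\frac1{2\lambda}\log N+\frac k\lambda\log\log N.
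\]
\begin{enumerate}[(i)]
\item There are $c,C>0$ such that, for every $s\in\mR$,
\begin{align}\label{window}
\Psi(c\,\e^{-2\lambda s})\leq\liminf_{N\to\infty}{\bf d}_N(t_N^*+s)
\leq\limsup_{N\to\infty}{\bf d}_N(t_N^*+s)\leq\Psi(C\e^{-2\lambda s}).
\end{align}
In particular, $t_{\rm mix}(\eps)=t_N^*+O(1)$ for every $\eps\in(0,1)$.
\item If the leading eigenvalues of $L_0$ and $L_1$ are real, there is $c_*>0$ such that
\[
\lim_{N\to\infty}{\bf d}_N(t_N^*+s)=\Psi(c_*\e^{-2\lambda s}),\qquad s\in\mR.
\]
\item Both assertions hold for $\hat{\bf d}_N$ and $\hat t_{\rm mix}$, with $(\lambda,k)$ replaced by $(\lambda_1,k_1)$.
\end{enumerate}
\end{theorem}

\begin{remark}
The bounds in \eqref{window} lie strictly between $0$ and $1$, so the window is exactly of order one. If $\lambda_1>\lambda_0$, there is a time interval of length of order $\log N$ on which the empirical measure is mixed while the labelled system is asymptotically singular to $\pi_N$.
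\end{remark}

The strict inequality in $(\mathbf{H_1})$ cannot be relaxed.

\begin{proposition}\label{slow}
If some equilibrium has $\lambda_1=0$, then there is $a>0$ such that $t_{\rm mix}(1/4)\geq\hat t_{\rm mix}(1/4)\geq N^a$ for all large $N$.
\end{proposition}

\subsection{The Gaussian profile in a basin of attraction}
We now assume only $(\mathbf{H_1})$. Let $\cB\subset\sP(\mM)$ be the set of initial laws for which the solution of \eqref{mv} converges to $\mu_*$. Write $T^j_t:=\e^{tL_j}$ and define the covariance operator $\Sigma$ on $\mH$ by
\begin{align}\label{Sigma}
\<f,\Sigma g\>:=2\int_0^\infty\mu_*\big(\nabla T^1_tf\cdot\nabla T^1_tg\big)\dif t.
\end{align}
By Lemma \ref{cov} below, $\Sigma$ is invertible, and $A:=\Sigma^{-1}-I$, extended by $A1=0$, has a smooth symmetric kernel $A(x,y)$ with respect to $\mu_*$. With $\det$ the Fredholm determinant, put
\[
G(\eta):=-\frac12\iint A(x,y)\,\eta(\dif x)\eta(\dif y),\qquad Z:=\sqrt{\det\Sigma}.
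\]

\begin{definition}\label{def}
A sequence $Q_N=\bigotimes_{i=1}^N(1+h^i)\mu_*$, with $h^i=h^{i,N}\in\mH$, is a {\rm near-equilibrium product} if $\max_i\|h^i\|_\infty\to0$. For such a sequence, set
\[
\bar h:=\frac1N\sum_ih^i,\qquad\bar\nu:=(1+\bar h)\mu_*,\qquad
\eta_N(y):=\sqrt N(m_y-\bar\nu),\qquad g_N:=Z^{-1}\e^{G(\eta_N)}.
\]
A sequence of probability measures $P_N=f_NQ_N$ is a {\rm Gaussian correction} of $Q_N$ if $f_N-g_N\to0$ in $Q_N$-probability.
\end{definition}

Gaussian corrections exist and are unique up to $o(1)$ in total variation; see Section 4.2. We fix an exchangeable Gaussian correction $\Pi_N$ of $\mu_*^{\otimes N}$ with positive density.

Given $\mu_0$, let $\nu^z_t$ be the law at time $t$ of the diffusion with generator $\sL_{\mu_t}$ started from $z\in\mM$. Then $\mu_t=\int\nu^z_t\mu_0(\dif z)$. For $t>0$, write $\nu^z_t=(1+h^z_t)\mu_*$ and $\mu_t=(1+h_t)\mu_*$, and define
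\[
r_0(t,\mu_0):=\int\|h^z_t-h_t\|_2^2\,\mu_0(\dif z),\qquad
r_1(t,\mu_0):=\<h_t,\Sigma^{-1}h_t\>.
\]
Whenever a configuration $x\in\mM^N$ is given, we take $\mu_0=m_x$ and set $Q^x_t:=\bigotimes_i\nu^{x_i}_t$.

\begin{theorem}[Basin-dependent profile]\label{main2}
Assume $(\mathbf{H_1})$, and let $\cC\subset\cB$ be compact. There is $c_0>0$ such that the following hold for all sequences $x=x^N$ and $t=t_N$ with $m_x\in\cC$, $t\to\infty$ and $t\leq\e^{c_0N}$.
\begin{enumerate}[(i)]
\item $Q^x_t$ is a near-equilibrium product, and $P^x_t$ is a Gaussian correction of it.
\item We have
\begin{align}
\|P^x_t-\Pi_N\|_\TV&=\Psi\big(Nr_0(t,m_x)+Nr_1(t,m_x)\big)+o(1),\label{prof}\\
\|\Sym P^x_t-\Pi_N\|_\TV&=\Psi\big(Nr_1(t,m_x)\big)+o(1).\label{profsym}
\end{align}
\item If $\pi_N(m_y\in\cC)\to1$, then $\|\pi_N-\Pi_N\|_\TV\to0$. This applies under $(\mathbf{H_2})$, with $\cC=\sP(\mM)$.
\end{enumerate}
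\end{theorem}

\begin{remark}
(i) The sequences are arbitrary, so the errors are uniform in $x$. If $\cC$ is a neighborhood of $\mu_*$, the proof of \eqref{window} applies to $\sup_{m_x\in\cC}\|P^x_t-\Pi_N\|_\TV$. Thus each linearly stable phase is reached with its own cutoff, and is then kept for an exponentially long time.

(ii) We do not determine the worst-case mixing time when $(\mathbf{H_2})$ fails, since escape from other invariant sets then contributes. Non-compact state spaces and singular kernels are not treated either.
\end{remark}

\subsection{Gradient systems and the $O(n)$ model}
Suppose that $b(x,y)=-\nabla_xU(x,y)$ with $U$ smooth and symmetric. An external potential $V$ is included by adding $V(x)+V(y)$ to $U$. Let $\mathsf U$ be the integral operator with kernel $U$ on $L^2(\mu_*)$, compressed to $\mH$. Then $I+\mathsf U$ is the Hessian at $\mu_*$ of the free energy
\[
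\mathcal F(\mu)=\int\mu\log\mu+\frac12\iint U\,\dif\mu\,\dif\mu.
\]

\begin{theorem}[Dichotomy for gradient systems]\label{grad}
Suppose that $\mu_*$ is the only equilibrium. If $I+\mathsf U$ is injective, then all conclusions of Theorem \ref{main1} hold, including the limit profiles, with $k=k_1=0$. Otherwise $t_{\rm mix}(1/4)\geq N^a$ for some $a>0$ and all large $N$.
\end{theorem}

\begin{corollary}[Mean-field $O(n)$ model]\label{on}
Let $\mM=\mathbb S^{n-1}$ with $n\geq2$, and $U(x,y)=-\beta\,x\cdot y$. For every $\beta<n$ and $\eps\in(0,1)$,
\begin{align*}
t_{\rm mix}(\eps)&=\frac{\log N}{2(n-1)\min\{1,1-\beta/n\}}+O(1),\\
\hat t_{\rm mix}(\eps)&=\frac{\log N}{2\min\{(n-1)(1-\beta/n),\,2n\}}+O(1),
\end{align*}
and both limit profiles exist. For $\beta\geq n$, $t_{\rm mix}(1/4)$ is at least a power of $N$.
\end{corollary}

\subsection{Non-reversible oscillators}
In the first model below, the coupling $K$ can be arbitrarily large when the phase lag $\alpha$ is close to $\pi/2$.

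\begin{theorem}\label{osc}
Let $\mM=\mR/2\pi\mathbb Z$ and $\eps\in(0,1)$.
\begin{enumerate}[(i)]
\item (Kuramoto--Sakaguchi model) If $b(x,y)=K\sin(y-x-\alpha)$ and $K\cos\alpha<2$, then
\[
t_{\rm mix}(\eps)=\frac{\log N}{2-(K\cos\alpha)_+}+O(1).
\]
\item (A Jordan block) If $b(x,y)=2\cos x\cos y$, then
\[
t_{\rm mix}(\eps)=\tfrac12\log N+\log\log N+O(1).
\]
\end{enumerate}
\end{theorem}

\section{Anchored stability estimates}

Set
\[
\ell_j(t):=(1+t)^{k_j}\e^{-\lambda_jt},\qquad
\ell(t):=(1+t)^k\e^{-\lambda t}\asymp\ell_0(t)+\ell_1(t).
\]
We extend $T^j_t$ by $T^j_t1=1$, and let it act on distributions by $(\rho T^j_t)(f):=\rho(T^j_tf)$.

\subsection{Reference semigroups and convolution inequalities}
The first lemma does not require $(\mathbf{H_1})$.

\begin{lemma}\label{semi}
Let $j\in\{0,1\}$ and $s\in\mR$.
\begin{enumerate}[(i)]
\item For $f\in H^s$ with $\mu_*(f)=0$ and $t>0$,
\[
\|T^j_tf\|_{H^s}\leq C_s\ell_j(t)\|f\|_{H^s},\qquad
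\|T^j_tf\|_{H^{s+1}}\leq C_s(1+t^{-1/2})\ell_j(t)\|f\|_{H^s}.
\]
\item For each $t\geq0$ there are smooth real $f,g\in\mH$ with $\|f\|_{H^\sigma}\leq1$, $\|g\|_\infty\leq1$ and $\<g,T^j_tf\>\geq c\,\ell_j(t)$.
\item If the leading eigenvalues of $L_j$ are real, then $T^j_t/\ell_j(t)$, restricted to mean-zero elements, converges in operator norm from $H^s$ to $H^{s+1}$ as $t\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Integration by parts shows that $B$ has a smooth kernel. Hence $L_j$ is a lower-order perturbation of $\Delta$. On every $H^s$ it has compact resolvent and generates an analytic semigroup, which gives (i) for $t\leq1$. Each right half-plane contains finitely many eigenvalues, and the generalized eigenfunctions are smooth.

Let $E$ be the real finite-dimensional space associated with the leading eigenvalues. On its spectral complement, the norm of $T^j_t:H^s\to H^{s+1}$ is $O(\e^{-\lambda't})$ for $t\geq1$, with some $\lambda'>\lambda_j$. On $E$, the Jordan form shows that the norm of $T^j_t$ is comparable to $\ell_j(t)$, and that $T^j_t/\ell_j(t)$ converges if $-\lambda_j$ is the only eigenvalue. This proves (i) and (iii). For (ii), choose $f\in E$ with $\|f\|_{H^\sigma}=1$ and $\|T^j_tf\|_2\geq c\,\ell_j(t)$. Then take $g=T^j_tf/\|T^j_tf\|_\infty$ and use the equivalence of norms on $E$.
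\end{proof}

It follows that $\|\rho T^j_t\|\leq C\ell_j(t)\|\rho\|$ when $\rho(1)=0$. Moreover, for all $\rho,\rho'\in H^{-\sigma}$,
\begin{align}\label{bil}
\big|\rho\big(b_{\rho'}\cdot\nabla T^j_tf\big)\big|\leq\sK_j(t)\|\rho\|\,\|\rho'\|\,\|f\|_{H^\sigma},
\qquad\sK_j(t):=C(1+t^{-1/2})\ell_j(t).
\end{align}
We assume $(\mathbf{H_1})$ from here to the end of Section 5.2. As $\ell_j(t-s)\ell_j(s)\leq(1+s)^{k_j}\ell_j(t)$, we have
\begin{align}\label{conv}
\sK_j(t-s)\ell_1(s)\ell_j(s)\leq C\ell_j(t)\big(1+(t-s)^{-1/2}\big)\e^{-\lambda_1s/2},\qquad0\leq s<t.
\end{align}
In particular, the integral of the left-hand side over $(0,t)$ is at most $C\ell_j(t)$. Put $\delta:=(2\|\sK_1\|_{L^1(\mR_+)})^{-1}$.

\begin{lemma}\label{gron}
Let $u\geq0$ be bounded and measurable on $[0,T]$, and let $a,M\geq0$. There is $C_M$, independent of $T$ and $a$, with the following properties.
\begin{enumerate}[(i)]
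\item If $u(t)\leq a\ell_j(t)+M\int_0^t\sK_j(t-s)\ell_1(s)u(s)\dif s$ on $[0,T]$, then $u\leq C_Ma\ell_j$.
\item If $u(t)\leq a+\int_0^t\sK_1(t-s)(M\ell_1(s)+\delta)u(s)\dif s$ on $[0,T]$, then $u\leq C_Ma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $v=u/\ell_j$. By \eqref{conv} and H\"older's inequality with exponents $3/2$ and $3$ for the measure $\e^{-\lambda_1s/2}\dif s$,
\[
v(t)^3\leq4a^3+C_M\int_0^t\e^{-\lambda_1s/2}v(s)^3\dif s.
\]
Now apply Gronwall's lemma.

(ii) Choose $T_0$ such that $M\ell_1\leq\delta/2$ on $[T_0,\infty)$. The H\"older and Gronwall inequalities give $u\leq C_Ma$ on $[0,T_0\wedge T]$. Splitting the integral at $T_0$, we obtain $\sup u\leq C_Ma+\frac34\sup u$.
\end{proof}

\subsection{The nonlinear flow and a tagged particle}
All spatial derivatives of $b_\mu$ are bounded uniformly in $\mu\in\sP(\mM)$. We use the following standard consequences, with constants independent of $\mu_0$ and of the starting time. The propagator of the linear equation $\partial_t\nu=\Delta\nu-\dv(\nu b_{\mu_t})$ over times at most one is bounded on every $H^s$. Over a unit time it maps $H^{-\sigma}$ boundedly into every $H^s$, and its kernel is bounded above and below by positive constants. Hence
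\begin{align}\label{two}
c\leq\nu^z_t\leq C,\qquad t\geq1,\ z\in\mM.
\end{align}
Also, for fixed $t$, the measures $\mu_t$ and $\nu^z_t$ depend continuously on $(z,\mu_0)$.

Write $e_t:=\mu_t-\mu_*$ and $\theta^z_t:=\nu^z_t-\mu_t$. By the definition of $B$,
\begin{align}\label{Bid}
\mu_*(b_\rho\cdot\nabla f)=\rho(Bf)\qquad\text{whenever }\rho(1)=0.
\end{align}
Differentiating $e_s(T^1_{t-s}f)$ and $\theta^z_s(T^0_{t-s}f)$ in $s$, we get
\begin{align}
e_t(f)&=e_0(T^1_tf)+\int_0^te_s\big(b_{e_s}\cdot\nabla T^1_{t-s}f\big)\dif s,\label{duh1}\\
\theta^z_t(f)&=\theta^z_0(T^0_tf)+\int_0^t\theta^z_s\big(b_{e_s}\cdot\nabla T^0_{t-s}f\big)\dif s.\label{duh0}
\end{align}

\begin{proposition}\label{flow}
\begin{enumerate}[(i)]
\item There is $\eps_0>0$ such that, if $\|e_0\|\leq\eps_0$, then $\mu_0\in\cB$ and
\begin{align}\label{lin}
\|e_t-e_0T^1_t\|\leq C\|e_0\|^2\ell_1(t),\qquad
\|\theta^z_t-\theta^z_0T^0_t\|\leq C\|e_0\|\ell_0(t).
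\end{align}
\item Let $\cC\subset\cB$ be compact. Uniformly in $\mu_0\in\cC$ and $z\in\mM$, we have $\|e_t\|\leq C\ell_1(t)$ and $\|\theta^z_t\|\leq C\ell_0(t)$ for $t\geq0$, and
\begin{align}\label{C1}
\|h_t\|_{C^1}\leq C\ell_1(t),\qquad\|h^z_t-h_t\|_{C^1}\leq C\ell_0(t),\qquad t\geq1.
\end{align}
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{bil} and \eqref{duh1},
\[
\|e_t\|\leq C_1\|e_0\|\ell_1(t)+\int_0^t\sK_1(t-s)\|e_s\|^2\dif s.
\]
As long as $\|e_s\|\leq2C_1\|e_0\|\ell_1(s)$, the integral is at most $C\|e_0\|^2\ell_1(t)$ by \eqref{conv}. For small $\eps_0$, continuity shows that this bound holds for all times. This gives the first estimate in \eqref{lin}.

By compactness and continuous dependence, all solutions starting in $\cC$ enter the ball $\{\|\mu-\mu_*\|<\eps_0\}$ within a bounded time. So $\|e_t\|\leq C\ell_1(t)$ on $\cC$. In both (i) and (ii), Lemma \ref{gron}(i) applied to \eqref{duh0} now gives $\|\theta^z_t\|\leq C\ell_0(t)$. Inserting this into \eqref{duh0} proves the second estimate in \eqref{lin}.

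Finally, $\theta^z_t$ solves the linear equation above. So does $e_t$, with the source term $-\dv(\mu_*b_{e_t})$, whose $H^s$ norms are $O(\|e_t\|)$. Smoothing over $[t-1,t]$ gives \eqref{C1}.
\end{proof}

\subsection{The empirical measure}

\begin{proposition}\label{fluct}
Let $\cC\subset\cB$ be compact. There are $c_0,C>0$ such that, for $m_x\in\cC$ and $0\leq t\leq\e^{c_0N}$,
\[
\mE\|m_{X_t}-\mu_t\|^3\leq CN^{-3/2},\qquad\Ent(P^x_t|Q^x_t)\leq C.
\]
\end{proposition}

\begin{proof}
Write $m_t=m_{X_t}$ and $\rho_t=m_t-\mu_t$, so that $\rho_0=0$.

\smallskip\noindent{\it Step 1. The noise.}
The process $\cM_t(f):=m_t(f)-m_0(f)-\int_0^tm_s(\sL_{m_s}f)\dif s$ is a martingale with bracket $\frac2N\int_0^tm_s(|\nabla f|^2)\dif s$. Since $H^{\sigma-2}\subset C^2$, $\cM$ is a continuous martingale in $H^{2-\sigma}$ whose trace bracket grows at rate at most $C/N$. A continuous martingale in a Hilbert space has the same norm and trace bracket as some martingale in $\mR^2$ \cite{KS}. The scalar exponential inequality therefore gives
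\begin{align}\label{Y}
\mP(Y_n\geq r)\leq C\e^{-cNr^2},\qquad Y_n:=\sup_{n\leq s\leq n+1}\|\cM_s-\cM_n\|_{H^{2-\sigma}}.
\end{align}
Let $J_t(f):=\int_0^t\dif\cM_s(T^1_{t-s}f)$. For an integer $n\leq t$ and $u=(n+1)\wedge t$, the contribution of $[n,u]$ equals
\[
(\cM_u-\cM_n)(T^1_{t-u}f)+\int_n^u(\cM_s-\cM_n)(L_1T^1_{t-s}f)\dif s.
\]
As $\cM(1)=0$, Lemma \ref{semi} yields
\begin{align}\label{J}
\|J_t\|\leq C\sum_{0\leq n\leq t}\ell_1(t-n)Y_n.
\end{align}

\smallskip\noindent{\it Step 2. Moments.}
By \eqref{Bid},
\[
m_s(\sL_{m_s}f)-\mu_s(\sL_{\mu_s}f)=\rho_s(L_1f)+\rho_s(b_{e_s}\cdot\nabla f)+(e_s+\rho_s)(b_{\rho_s}\cdot\nabla f).
\]
It\^o's formula for $\rho_s(T^1_{t-s}f)$ and \eqref{bil} give
\begin{align}\label{volt}
\|\rho_t\|\leq\|J_t\|+\int_0^t\sK_1(t-s)\big(C\ell_1(s)+\|\rho_s\|\big)\|\rho_s\|\dif s.
\end{align}
Let $\Omega_N$ be the event that $Y_n\leq\delta'$ for all $n\leq\e^{c_0N}$. On $\Omega_N$, Lemma \ref{gron}(ii) gives $\|\rho_t\|\leq C\delta'$ as long as $t\leq\e^{c_0N}$ and $\|\rho\|$ has not reached $\delta$. Fix $\delta'$ with $C\delta'<\delta$. Then $\|\rho_t\|\leq\delta$ on $\Omega_N$ for all $t\leq\e^{c_0N}$. By \eqref{Y}, we can choose $c_0$ so that $\mP(\Omega_N^c)\leq C\e^{-c_0N}$.

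By \eqref{Y}--\eqref{volt} and Minkowski's inequality, the function $u(t):=(\mE[\mathbf 1_{\Omega_N}\|\rho_t\|^3])^{1/3}$ satisfies the hypothesis of Lemma \ref{gron}(ii) with $a=CN^{-1/2}$. Since $\|\rho_t\|$ is bounded, the moment estimate follows.

\smallskip\noindent{\it Step 3. Entropy.}
This is the usual relative entropy computation, cf.\ \cite{Yau,JW}. The drifts of the $i$th particle in the interacting and the independent systems differ by $b_{\rho_t}(X^i_t)$, and
\[
\mE\sum_i|b_{\rho_t}(X^i_t)|^2\leq CN\,\mE\|\rho_t\|^2\leq C.
\]
Girsanov's theorem bounds $\Ent(P^x_t|Q^x_t)$ for $t\leq1$. For $t\geq1$, \eqref{two}, the Holley--Stroock lemma and tensorization \cite{BGL} show that $Q^x_t$ satisfies logarithmic Sobolev and Poincar\'e inequalities with uniform constants. With $f_t=\dif P^x_t/\dif Q^x_t$, we obtain
\begin{align*}
\frac{\dif}{\dif t}\Ent(P^x_t|Q^x_t)
&=-\mE|\nabla\log f_t(X_t)|^2+\mE\sum_ib_{\rho_t}(X^i_t)\cdot\nabla_i\log f_t(X_t)\\
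&\leq-\tfrac12\mE|\nabla\log f_t(X_t)|^2+C\leq-c\Ent(P^x_t|Q^x_t)+C.
\end{align*}
The entropy bound follows.
\end{proof}

\section{Gaussian correction of the product law}

\subsection{The covariance operator}
For a vector field $w$, put $\dv_*w:=\dv w+v_*\cdot w$, where $v_*:=\nabla\log\mu_*$. Let $D:=-\dv_*\nabla$. Stationarity of $\mu_*$ and \eqref{Bid} give
\begin{align}\label{adj}
L_0^\dagger=\Delta+(2v_*-b_{\mu_*})\cdot\nabla,\qquad L_0+L_0^\dagger=-2D,\qquad B^\dagger g=-\dv_*b_{g\mu_*}.
\end{align}

\begin{lemma}\label{cov}
\begin{enumerate}[(i)]
\item The operator $\Sigma$ is positive and invertible, and $\Sigma-I$ and $A$ have smooth symmetric kernels.
\item Let $F(x,y):=b(x,y)+\nabla_xA(x,y)$. For $\eta\in H^{-\sigma}$ with $\eta(1)=0$, put $\phi:=\int A(\cdot,y)\eta(\dif y)$ and $F_\eta:=b_\eta+\nabla\phi$. Then
\begin{align}\label{ric}
\eta\big(L_0^\dagger\phi+\dv_*b_\eta\big)=\mu_*(F_\eta\cdot\nabla\phi).
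\end{align}
\item Let $\kappa(y):=\dv[F(y,y)]-(\dv_1F)(y,y)$, where $\dv_1$ acts on the first variable only. Then $\mu_*(\kappa)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Insert $2D=-L_1-L_1^\dagger+B+B^\dagger$ into \eqref{Sigma} to get
\[
S:=\Sigma-I=\int_0^\infty(T^1_t)^\dagger(B+B^\dagger)T^1_t\,\dif t.
\]
By Lemma \ref{semi} and duality, $S$ maps $H^{-s}$ to $H^s$ for every $s$, so it has a smooth kernel. By \eqref{Sigma}, $\<f,\Sigma f\>>0$ for $f\neq0$. Since $S$ is compact, $\Sigma$ is invertible. The identity $A=-S+S\Sigma^{-1}S$ shows that $A$ has a smooth kernel too.

(ii) Differentiating the integrand of \eqref{Sigma} in time gives the Lyapunov equation
\begin{align}\label{lyap}
\Sigma L_1+L_1^\dagger\Sigma=-2D
\end{align}
on smooth functions in $\mH$. Both sides of \eqref{ric} are continuous in $\eta\in H^{-\sigma}$, so we may take $\eta=g\mu_*$ with $g\in\mH$ smooth. Then $\phi=Ag$. Let $u:=\Sigma^{-1}g=g+\phi$. By \eqref{lyap}, $\<L_1u,g\>=-\<Du,u\>=\<L_0u,u\>$. Hence
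\[
\<Bg,g\>+\<B\phi,g\>=\<L_0u,\phi\>=\<g,L_0^\dagger\phi\>-\mu_*(|\nabla\phi|^2).
\]
Here $\<Bg,g\>=-\eta(\dv_*b_\eta)$ and $\<B\phi,g\>=\mu_*(b_\eta\cdot\nabla\phi)$, which gives \eqref{ric}.

(iii) Integrating by parts,
\[
\mu_*(\kappa)=-\int\big((\dv_1F)(y,y)+v_*(y)\cdot F(y,y)\big)\mu_*(\dif y).
\]
This is the trace of the smoothing operator $g\mapsto-\dv_*\int F(\cdot,y)g(y)\mu_*(\dif y)$ on $L^2(\mu_*)$. Its range lies in $\mH$, and on $\mH$ it equals $B^\dagger+DA$. Thus $2\mu_*(\kappa)=\tr(B+B^\dagger+2AD)$. Multiplying \eqref{lyap} on the left by $I+A$, we find
\[
B+B^\dagger+2AD=-\big(AL_1^\dagger+L_1^\dagger S+AL_1^\dagger S\big).
\]
Each product contains a smoothing factor, so the trace is cyclic. The trace of the right-hand side is $-\tr(L_1^\dagger(A+S+SA))$. It vanishes because $(I+S)(I+A)=I$.
\end{proof}

\subsection{Properties of Gaussian corrections}
Let $\xi$ be the centered Gaussian element of $H^{-\sigma}$ with $\mE\,\xi(f)^2=\operatorname{Var}_{\mu_*}(f)$. Let $\alpha_n>-1$ be the non-zero eigenvalues of $A$, with orthonormal eigenfunctions $\varphi_n$. The $\alpha_n$ are absolutely summable, the $\xi(\varphi_n)$ are independent standard normal variables, and
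\begin{align}\label{Gxi}
G(\xi)=-\frac12\sum_n\alpha_n\xi(\varphi_n)^2,\qquad\mE\,\e^{G(\xi)}=\prod_n(1+\alpha_n)^{-1/2}=Z.
\end{align}
So $g_\infty:=Z^{-1}\e^{G(\xi)}$ is positive and has mean one. Recall that $P_N$ is {\it contiguous} to $Q_N$ if $Q_N(E_N)\to0$ implies $P_N(E_N)\to0$.

\begin{lemma}\label{corr}
Let $Q_N$ be a near-equilibrium product, and let $P_N=f_NQ_N$ be probability measures.
\begin{enumerate}[(i)]
\item We have $\int\|\eta_N\|^2\dif Q_N\leq C$. Under $Q_N$, $\eta_N$ and $g_N$ converge in law to $\xi$ and $g_\infty$.
\item $P_N$ is a Gaussian correction of $Q_N$ if and only if
\begin{align}\label{trunc}
\lim_{r\to\infty}\limsup_{N\to\infty}\int|f_N-g_N\wedge r|\,\dif Q_N=0.
\end{align}
In this case $(f_N)$ is uniformly integrable, and $P_N$ and $Q_N$ are mutually contiguous.
\item If $(f_N)$ is uniformly integrable and $\int(f_N-g_N)_+\dif Q_N\to0$, then \eqref{trunc} holds.
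\end{enumerate}
\end{lemma}

\begin{proof}
(i) By independence, $\eta_N$ has a bounded second moment in $H^{1-\sigma}$, so it is tight in $H^{-\sigma}$. Lindeberg's theorem identifies the limit, and $G$ is continuous on $H^{-\sigma}$.

(ii) If $f_N-g_N\to0$ in probability, then $f_N$ converges in law to $g_\infty$. All these variables are non-negative with mean one, so $(f_N)$ is uniformly integrable. The integral in \eqref{trunc} then tends to $\mE(g_\infty-r)_+$. Uniform integrability gives contiguity in one direction, and $g_\infty>0$ gives the other. Conversely, \eqref{trunc} and tightness of $g_N$ imply $f_N-g_N\to0$ in probability.

(iii) The integral in \eqref{trunc} is at most
\[
2\int(f_N-g_N)_+\dif Q_N+2\int(f_N-r)_+\dif Q_N+\int(g_N\wedge r)\,\dif Q_N-1,
\]
and $\int(g_N\wedge r)\dif Q_N\to\mE(g_\infty\wedge r)\leq1$.
\end{proof}

By \eqref{trunc}, two Gaussian corrections of $Q_N$ are at distance $o(1)$. To construct one, let $r_N\to\infty$ so slowly that $\int(g_N\wedge r_N)\dif Q_N\to1$, and normalize $(g_N\wedge r_N)Q_N$. For $Q_N=\mu_*^{\otimes N}$ this provides $\Pi_N$.

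\subsection{Comparison with an explicit approximate solution}
Fix a compact set $\cC\subset\cB$ and $x$ with $m_x\in\cC$. For $t\geq1$ and $y\in\mM^N$, define
\[
\eta_t(y):=\sqrt N(m_y-\mu_t),\qquad G_t:=G(\eta_t),\qquad q_t:=Z^{-1}\e^{G_t}Q^x_t.
\]
The function $q_t$ is positive, but we make no claim about its total mass. Define its residual $\cR_t$ by
\[
\partial_tq_t=(\sL^N)^*q_t+\cR_tq_t,
\]
where $*$ denotes the adjoint with respect to volume.

\begin{lemma}\label{res}
For $1\leq t\leq\e^{c_0N}$, we have $\int|\cR_t|\,\dif P^x_t\leq C(\ell(t)+N^{-1/2})$.
\end{lemma}

\begin{proof}
Write $\eta=\eta_t(y)$, $\nu^i=\nu^{x_i}_t$ and $v^i=\nabla\log\nu^i$. Let $\phi,F_\eta,\kappa$ be as in Lemma \ref{cov}.

\smallskip\noindent{\it Step 1. An exact formula.}
The drift of the $i$th particle is $b_{\mu_t}(y_i)+\beta_i$, where $\beta_i:=N^{-1/2}b_\eta(y_i)$. Using the equations of the $\nu^i$, we get
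\[
\cR_t=\partial_tG_t-\sum_i\Big[\dv_i(\nabla_iG_t-\beta_i)+(2v^i-b_{\mu_t})\cdot\nabla_iG_t-v^i\cdot\beta_i+(\nabla_iG_t-\beta_i)\cdot\nabla_iG_t\Big],
\]
with $v^i$ and $b_{\mu_t}$ evaluated at $y_i$. By symmetry of $A$,
\[
\partial_tG_t=\sqrt N\mu_t(\sL_{\mu_t}\phi),\qquad\nabla_iG_t=-N^{-1/2}\nabla\phi(y_i).
\]
Thus $\nabla_iG_t-\beta_i=-N^{-1/2}F_\eta(y_i)$. Since $\eta$ depends on $y_i$ through $N^{-1/2}\delta_{y_i}$,
\[
\dv_i(\nabla_iG_t-\beta_i)=-N^{-1/2}(\dv F_\eta)(y_i)-N^{-1}\kappa(y_i).
\]
Therefore, with $\psi^i:=\dv F_\eta+v^i\cdot(2\nabla\phi+b_\eta)-b_{\mu_t}\cdot\nabla\phi$,
\[
\cR_t=\sqrt N\mu_t(\sL_{\mu_t}\phi)+N^{-1/2}\sum_i\psi^i(y_i)-m_y(F_\eta\cdot\nabla\phi-\kappa).
\]
Integration by parts gives $\nu^i(\psi^i)=-\nu^i(\sL_{\mu_t}\phi)$, and $\mu_t=N^{-1}\sum_i\nu^i$. Hence
\begin{align}\label{R1}
\cR_t=N^{-1/2}\sum_i(\delta_{y_i}-\nu^i)(\psi^i)-m_y(F_\eta\cdot\nabla\phi-\kappa).
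\end{align}

\smallskip\noindent{\it Step 2. Cancellation at the anchor.}
By \eqref{adj},
\[
\psi^i=L_0^\dagger\phi+\dv_*b_\eta+(v^i-v_*)\cdot(2\nabla\phi+b_\eta)-b_{e_t}\cdot\nabla\phi.
\]
For vector fields $w$ of class $H^\sigma$, put
\[
\zeta(w):=N^{-1/2}\sum_i(\delta_{y_i}-\nu^i)\big((v^i-v_*)\cdot w\big),
\]
and let $\|\zeta\|$ be the dual norm. By \eqref{ric} and $\mu_*(\kappa)=0$, formula \eqref{R1} reduces to
\[
\cR_t=\zeta(2\nabla\phi+b_\eta)-\eta(b_{e_t}\cdot\nabla\phi)-(m_y-\mu_*)(F_\eta\cdot\nabla\phi-\kappa).
\]
Every $C^n$ norm of $\phi$ and $b_\eta$ is $O(\|\eta\|)$, and $m_y-\mu_*=e_t+N^{-1/2}\eta$. Consequently,
\begin{align}\label{R2}
|\cR_t|\leq C\|\zeta\|\,\|\eta\|+C\big(\ell(t)+N^{-1/2}\|\eta\|\big)\big(1+\|\eta\|^2\big).
\end{align}

\smallskip\noindent{\it Step 3. Expectations.}
By \eqref{two} and \eqref{C1}, $\|v^i-v_*\|_\infty\leq C\ell(t)$. Under $Q^x_t$, the variable $\zeta$ is thus a sum of $N$ independent centered elements of a Hilbert space, each of norm at most $C\ell(t)N^{-1/2}$. Its second moment is at most $C\ell(t)^2$, and the bounded differences inequality gives
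\[
\int\exp\big(c\|\zeta\|^2/\ell(t)^2\big)\dif Q^x_t\leq2.
\]
The entropy inequality $\int u\,\dif P\leq\Ent(P|Q)+\log\int\e^u\dif Q$ and Proposition \ref{fluct} yield $\int\|\zeta\|^2\dif P^x_t\leq C\ell(t)^2$. The same proposition gives $\int\|\eta\|^3\dif P^x_t\leq C$. Integrating \eqref{R2} proves the lemma.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main2}(i)}]
By \eqref{C1}, $Q^x_s$ is a near-equilibrium product whenever $s=s_N\to\infty$. Write $p_s$ for the smooth positive density of $P^x_s$, and set
\[
f_s:=p_s/Q^x_s,\qquad g_s:=Z^{-1}\e^{G_s},\qquad u_s:=q_s/p_s=g_s/f_s.
\]
By the entropy bound of Proposition \ref{fluct}, the $f_s$ are uniformly integrable under $Q^x_s$, uniformly in $N$ and $1\leq s\leq\e^{c_0N}$. Let $\tau:=\min\{t/2,N^{1/4}\}$. Then $\tau\to\infty$, and by Lemma \ref{res},
\begin{align}\label{epsN}
\eps_N:=\int_{t-\tau}^t\int|\cR_s|\,\dif P^x_s\,\dif s\longrightarrow0.
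\end{align}
For every smooth $\Theta:(0,\infty)\to\mR$, integration by parts gives
\begin{align}\label{diss}
\frac{\dif}{\dif s}\int\Theta(u_s)p_s=-\int\Theta''(u_s)|\nabla u_s|^2p_s+\int u_s\Theta'(u_s)\cR_s\,p_s.
\end{align}
We use this identity with two different choices of $\Theta$.

\smallskip\noindent{\it Step 1. A time with small dissipation.}
Take $\Theta(u)=u/(1+u)$ and put $w_s:=\Theta(u_s)=g_s/(f_s+g_s)$. Both $\Theta(u)$ and $u\Theta'(u)$ lie in $[0,1]$. The first term on the right of \eqref{diss} equals $2\int|\nabla w_s|^2(p_s+q_s)$. Integrating over $[t-\tau,t]$, we find $s=s_N$ in this interval such that
\begin{align}\label{good}
\int|\nabla w_s|^2g_s\,\dif Q^x_s\leq\frac{1+\eps_N}{2\tau}\longrightarrow0.
\end{align}

\smallskip\noindent{\it Step 2. Identification at that time.}
In this step we drop the index $s$ and write $Q=Q^x_s$. We have $|G|+|\nabla G|^2\leq C\|\eta\|^2$, and the right-hand side has bounded $Q$-mean. For $r>0$, let $\chi:=\min\{1,(2+G/r)_+\}$. Then
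\[
Q(\chi\neq1)\leq C/r,\qquad\int|\nabla\chi|^2\dif Q\leq C/r^2,\qquad\chi^2\leq Z\e^{2r}g.
\]
Since $0\leq w\leq1$, the uniform Poincar\'e inequality for $Q$ gives
\[
\operatorname{Var}_Q(w)\leq2\operatorname{Var}_Q(\chi w)+\frac Cr
\leq C\e^{2r}\int|\nabla w|^2g\,\dif Q+\frac C{r^2}+\frac Cr.
\]
Let $N\to\infty$ and then $r\to\infty$. By \eqref{good}, $w-\bar w\to0$ in $Q$-probability, where $\bar w:=\int w\,\dif Q$.

The variables $1/w=1+f/g$ are tight, because $f$ has mean one and $g$ converges in law to $g_\infty>0$. Hence $\bar w$ stays away from zero. It follows that $f-a_Ng\to0$ in probability, where the constants $a_N:=1/\bar w-1$ are bounded. If $a_N\to a$ along a subsequence, then $f$ converges in law to $ag_\infty$, and uniform integrability forces $a=1$. Thus $f-g\to0$ in probability. Since $(f-g)_+\leq f$, we conclude that
\begin{align}\label{ats}
\int(f_s-g_s)_+\dif Q^x_s\longrightarrow0.
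\end{align}

\smallskip\noindent{\it Step 3. Transfer to time $t$.}
Approximate $(1-u)_+$ uniformly by smooth convex functions $\Theta$ which vanish on $[2,\infty)$ and satisfy $|\Theta'|\leq1$. Integrating \eqref{diss} from $s$ to $t$ and passing to the limit, we get
\[
\int(f_t-g_t)_+\dif Q^x_t\leq\int(f_s-g_s)_+\dif Q^x_s+2\eps_N.
\]
The right-hand side tends to zero by \eqref{epsN} and \eqref{ats}. Lemma \ref{corr}(ii) and (iii) finish the proof.
\end{proof}

\section{Total variation profile and cutoff}

\subsection{Distances between Gaussian corrections}
The next proof uses Le Cam's theory of contiguity; see \cite[Chapter 6]{vdV}.

\begin{lemma}\label{lan}
Let $P_N$ be a Gaussian correction of a near-equilibrium product $Q_N$. In the notation of Definition \ref{def},
\[
\|P_N-\Pi_N\|_\TV=\Psi(R_N)+o(1),\qquad R_N:=\sum_i\|h^i-\bar h\|_2^2+N\<\bar h,\Sigma^{-1}\bar h\>.
\]
\end{lemma}

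\begin{proof}
Let $V_N:=\sum_i\|h^i\|_2^2$. Then $R_N=V_N+N\<\bar h,A\bar h\>$ and $R_N\asymp V_N$. Passing to subsequences, we may assume that $V_N\to V$ and $R_N\to R$ in $[0,\infty]$.

Suppose that $V=\infty$. The Hellinger affinity of $Q_N$ and $\mu_*^{\otimes N}$ is $\prod_i\mu_*(\sqrt{1+h^i})\leq\e^{-cV_N}$, which tends to zero. So there are sets $E_N$ with $Q_N(E_N)\to1$ and $\mu_*^{\otimes N}(E_N)\to0$. By contiguity, $P_N(E_N)\to1$ and $\Pi_N(E_N)\to0$, as required.

Now let $V<\infty$. Under $\mu_*^{\otimes N}$, the sum $\sum_ih^i(y_i)^2$ has mean $V_N$ and variance at most $V_N\max_i\|h^i\|_\infty^2$. Taylor's formula gives
\[
\log\frac{\dif Q_N}{\dif\mu_*^{\otimes N}}=\sum_ih^i(y_i)-\frac{V_N}2+o(1)
\]
in probability. The limit law is normal with mean $-V/2$ and variance $V$, so $Q_N$ and $\mu_*^{\otimes N}$ are mutually contiguous. Hence all four sequences of measures are. With $\xi_N:=\sqrt N(m_y-\mu_*)$, we have
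\[
G(\eta_N)-G(\xi_N)=\sum_i(A\bar h)(y_i)-\frac N2\<\bar h,A\bar h\>.
\]
Therefore, in probability,
\[
\log\frac{\dif P_N}{\dif\Pi_N}=\Lambda_N-\frac{R_N}2+o(1),\qquad\Lambda_N:=\sum_i(h^i+A\bar h)(y_i).
\]
Under $\mu_*^{\otimes N}$, the summands of $\Lambda_N$ are centered and uniformly small, and their total variance is bounded. By Lindeberg's theorem, $(\xi_N,\Lambda_N)$ converges along a further subsequence to a centered Gaussian pair $(\xi,\Lambda)$. By Lemma \ref{corr}(ii), its limit law under $\Pi_N$ is the law of $(\xi,\Lambda)$ weighted by $g_\infty$.

The variable $\Lambda$ is a square-summable combination of the $\xi(\varphi_n)$ plus an independent centered normal variable. By \eqref{Gxi}, the weight only changes the variance of $\xi(\varphi_n)$ to $(1+\alpha_n)^{-1}$. So $\Lambda$ is still centered normal under the weighted law, whose expectation we denote by $\tilde\mE$. Contiguity of $P_N$ to $\Pi_N$ forces $\tilde\mE\,\e^{\Lambda-R/2}=1$, so the variance of $\Lambda$ is $R$. Finally,
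\[
\|P_N-\Pi_N\|_\TV=\int\Big(1-\frac{\dif P_N}{\dif\Pi_N}\Big)_+\dif\Pi_N\longrightarrow\tilde\mE\big(1-\e^{\Lambda-R/2}\big)_+=\Psi(R).\qedhere
\]
\end{proof}

The following bound, and the use of permanents and complex Gaussians to prove it, come from \cite{HN}. We include the short argument.

\begin{lemma}\label{sym}
If $Q_N$ is a near-equilibrium product, then $\|\Sym Q_N-\bar\nu^{\otimes N}\|_\TV\to0$.
\end{lemma}

\begin{proof}
Write $(1+h^i)\mu_*=(1+a_i)\bar\nu$. Then $\sum_ia_i=0$ and $\gamma:=N^{-1}\sum_i\bar\nu(a_i^2)\to0$. Let $(z_i)_{i=1}^N$ be a circular complex Gaussian vector with covariance $\bar\nu(a_ia_j)$, so that $\sum_iz_i=0$. Let $z_0$ be an independent standard complex Gaussian, and put $Y:=N^{-1}\sum_{i\geq1}|z_i|^2$. By Wick's formula and the arithmetic--geometric mean inequality,
\begin{align*}
\int\Big(\frac{\dif\Sym Q_N}{\dif\bar\nu^{\otimes N}}\Big)^2\dif\bar\nu^{\otimes N}
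&=\frac1{N!}\sum_{\varpi\in\mathfrak S_N}\prod_i\big(1+\bar\nu(a_ia_{\varpi(i)})\big)
=\frac1{N!}\mE\prod_{i=1}^N|z_0+z_i|^2\\
&\leq\frac1{N!}\mE\big(|z_0|^2+Y\big)^N=\sum_{n=0}^N\frac{\mE Y^n}{n!}\leq\mE\,\e^Y.
\end{align*}
The variable $Y$ is a sum of independent exponential variables whose means add up to $\gamma$. Hence $\mE\,\e^Y\leq(1-\gamma)^{-1}$ when $\gamma<1$, and the $\chi^2$ divergence tends to zero.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main2}(ii) and (iii)}]
Part (i) and Lemma \ref{lan} give \eqref{prof}. The function $g_t\wedge r$ is bounded and symmetric, and $\Sym$ contracts total variation. So \eqref{trunc} and Lemma \ref{sym} show that $\Sym P^x_t$ is a Gaussian correction of $\mu_t^{\otimes N}$. Lemma \ref{lan}, with all $h^i$ equal to $h_t$, gives \eqref{profsym}.

For (iii), take $t=N$. By \eqref{C1} and \eqref{prof}, $\sup_{m_x\in\cC}\|P^x_N-\Pi_N\|_\TV\to0$. It remains to use $\pi_N=\int P^x_N\,\pi_N(\dif x)$.
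\end{proof}

\subsection{Proof of the cutoff theorem}

\begin{proof}[{\bf Proof of Theorem \ref{main1}}]
Apply Theorem \ref{main2} with $\cC=\sP(\mM)$. For $t\asymp\log N$,
\begin{align}\label{dN}
\begin{split}
{\bf d}_N(t)&=\Psi\Big(N\sup_x(r_0+r_1)(t,m_x)\Big)+o(1),\\
\hat{\bf d}_N(t)&=\Psi\Big(N\sup_xr_1(t,m_x)\Big)+o(1).
\end{split}
\end{align}

\smallskip\noindent{\it Step 1. Location and window.}
We claim that, for all large $N$,
\begin{align}\label{order}
\sup_xr_j(t,m_x)\asymp\ell_j(t)^2,\qquad t\geq1,\ j=0,1.
\end{align}
The upper bounds follow from \eqref{C1}.

For $j=1$, take $f,g$ from Lemma \ref{semi}(ii), and fix a small $\eps>0$. By \eqref{dense}, for large $N$ there is $x$ with $\|m_x-(1+\eps g)\mu_*\|\leq\eps^2$. By \eqref{lin},
\[
e_t(f)\geq\eps\<g,T^1_tf\>-C\eps^2\ell_1(t)\geq(c\eps-C\eps^2)\ell_1(t).
\]
Since $r_1\geq c\|h_t\|_2^2\geq c\,e_t(f)^2$, the lower bound follows.

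For $j=0$, take $f$ from Lemma \ref{semi}(ii), so that $\|T^0_tf\|_2\geq c\,\ell_0(t)$. Choose $x$ with $\|m_x-\mu_*\|\leq CN^{-1/2}$. By \eqref{lin}, uniformly in $z$,
\[
\theta^z_t(f)=T^0_tf(z)+O\big(N^{-1/2}\ell_0(t)\big).
\]
As $H^\sigma$ is an algebra, $m_x((T^0_tf)^2)=\|T^0_tf\|_2^2+O(N^{-1/2}\ell_0(t)^2)$. For large $N$ we get
\[
r_0(t,m_x)\geq c\int\theta^z_t(f)^2\,m_x(\dif z)\geq c\,\ell_0(t)^2.
\]
This proves \eqref{order}. Since
\begin{align}\label{scale}
N\ell(t_N^*+s)^2\longrightarrow(2\lambda)^{-2k}\e^{-2\lambda s},
\end{align}
\eqref{window} follows from \eqref{dN}. Monotonicity of ${\bf d}_N$ gives the statement on $t_{\rm mix}$.

\smallskip\noindent{\it Step 2. The limit profile.}
Suppose that the leading eigenvalues are real. Divide \eqref{duh1} by $\ell_1(t)$ and \eqref{duh0} by $\ell_0(t)$. By \eqref{conv}, the integrals over $s\geq T$ then have norm at most $C\e^{-\lambda_1T/2}$, uniformly in $t$, $z$ and $\mu_0$. For $s\in[0,T]$, the operators $T^j_{t-s}/\ell_j(t)$ converge uniformly as $t\to\infty$, by Lemma \ref{semi}(iii). Thus $e_t/\ell_1(t)$ and $\theta^z_t/\ell_0(t)$ converge in $H^{-\sigma}$, uniformly in $(z,\mu_0)$. By \eqref{C1} and interpolation, they converge uniformly in $L^2$ as well.

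The same interpolation shows that $r_j(t,\cdot)$ is continuous on $\sP(\mM)$ for $t\geq1$. Hence $(r_0+r_1)(t,\cdot)/\ell(t)^2$ converges uniformly to a continuous function $r_\infty$, and $\max r_\infty>0$ by \eqref{order}. Combining \eqref{dense}, \eqref{dN} and \eqref{scale} proves (ii) with
\[
c_*=(2\lambda)^{-2k}\max_{\sP(\mM)}r_\infty.
\]
For (iii), use the second line of \eqref{dN} in both steps, with $\ell_1$ in place of $\ell$.
\end{proof}

\subsection{Slow mixing when the gap vanishes}

\begin{proof}[{\bf Proof of Proposition \ref{slow}}]
Now $\ell_1(t)=(1+t)^{k_1}$. Lemma \ref{semi}, \eqref{bil}, \eqref{Y} and \eqref{J} remain valid. Put $\rho_t:=m_{X_t}-\mu_*$. The computation leading to \eqref{volt}, with $\mu_*$ in place of $\mu_t$, gives
\begin{align}\label{crit}
\|\rho_t-\rho_0T^1_t\|\leq\|J_t\|+\int_0^t\sK_1(t-s)\|\rho_s\|^2\dif s.
\end{align}
Let $T:=N^a$ with $(k_1+1)a=1/30$. On $[0,T]$, the quantities $\ell_1(t)$, $\sum_{n\leq t}\ell_1(t-n)$ and $\int_0^t\sK_1$ are $O(N^{1/30})$. With probability tending to one, $Y_n\leq N^{-2/5}$ for all $n\leq T$. We work on this event.

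Suppose that $\|\rho_0\|\leq CN^{-1/4}$. Then $\|\rho_0T^1_t\|=o(N^{-1/5})$ on $[0,T]$. As long as $\|\rho_s\|\leq N^{-1/5}$, the right-hand side of \eqref{crit} is $O(N^{-11/30})$. By continuity this holds up to time $T$, and so $\|\rho_T-\rho_0T^1_T\|=o(N^{-1/4})$.

Take $f,g$ from Lemma \ref{semi}(ii) at time $T$. By \eqref{dense}, choose $x^\pm$ with
\[
\|m_{x^\pm}-(1\pm N^{-1/4}g)\mu_*\|\leq CN^{-1/2}.
\]
Starting from $x^\pm$, we have $\pm m_{X_T}(f)>0$ with probability tending to one. The two laws of $m_{X_T}$ are thus asymptotically singular, and $\liminf_N\hat{\bf d}_N(T)\geq1/2$. Since ${\bf d}_N\geq\hat{\bf d}_N$, the proposition follows.
\end{proof}

\section{Gradient systems and non-reversible oscillators}

\subsection{Gradient systems}

\begin{proof}[{\bf Proof of Theorem \ref{grad}}]
Along \eqref{mv}, for $t>0$,
\[
\frac{\dif}{\dif t}\mathcal F(\mu_t)=-\int|\nabla\log\mu_t-b_{\mu_t}|^2\dif\mu_t.
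\]
The orbit $(\mu_t)_{t\geq1}$ is precompact in $C^2$ and bounded below by a positive constant. By LaSalle's principle, all its limit points are equilibria. So uniqueness gives $(\mathbf{H_2})$. Since $\mathcal F$ decreases along every solution, $\mu_*$ minimizes $\mathcal F$, and hence $I+\mathsf U\geq0$.

At any equilibrium $b_{\mu_*}=v_*$, so that $L_0=-D$. Integration by parts gives $B=-\mathsf UD$. Therefore
\[
L_1=-(I+\mathsf U)D,\qquad\<L_1f,Dg\>=-\<(I+\mathsf U)Df,Dg\>.
\]
Thus $L_1$ is symmetric for the inner product $\<f,Dg\>$. Its eigenvalues are real and it has no non-trivial Jordan blocks; the same is true of $L_0$. If $I+\mathsf U$ is injective, all eigenvalues of $L_1$ are negative, and Theorem \ref{main1} applies. Otherwise $\lambda_1=0$, and Proposition \ref{slow} applies.
\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{on}}]
Let $\omega$ be the uniform probability measure on $\mathbb S^{n-1}$. An equilibrium with mean $v\in\mR^n$ is proportional to $\e^{\beta v\cdot x}\omega$. From $\omega(x_1^{2j+2})=\frac{2j+1}{n+2j}\,\omega(x_1^{2j})$, a comparison of power series gives
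\[
0<\frac{\omega(x_1\e^{rx_1})}{\omega(\e^{rx_1})}<\frac rn,\qquad r>0.
\]
For $\beta\leq n$ this forces $v=0$, so $\omega$ is the only equilibrium. On spherical harmonics of degree $j\geq1$, $D$ equals $j(j+n-2)$. The operator $\mathsf U$ equals $-\beta/n$ in degree one and vanishes in higher degrees. Hence
\[
\lambda_0=n-1,\qquad\lambda_1=\min\{(n-1)(1-\beta/n),\,2n\},
\]
and Theorem \ref{grad} settles the case $\beta\leq n$.

For $\beta>n$, the Hessian at $\omega$ has a negative direction. A minimizer of $\mathcal F$ is therefore an equilibrium with $v\neq0$. Its Hessian is non-negative, and rotations provide a null direction. So $\lambda_1=0$ at this equilibrium, and Proposition \ref{slow} applies.
\end{proof}

\subsection{Oscillators on the circle}

\begin{proof}[{\bf Proof of Theorem \ref{osc}}]
In both models the uniform law $\mu_*$ satisfies $b_{\mu_*}=0$. It is an equilibrium, with $L_0=\partial_x^2$, $\lambda_0=1$ and $k_0=0$. For $t>0$, put
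\[
E(t):=\Ent(\mu_t|\mu_*),\qquad I(t):=\int|\partial_x\log\mu_t|^2\dif\mu_t,\qquad z(t):=\int\e^{\mathrm ix}\mu_t(\dif x).
\]
The sharp logarithmic Sobolev inequality on the circle \cite{BGL} states that $I\geq2E$. The entropy inequality and $\mu_*(\e^{r\cos})\leq\e^{r^2/4}$ give $E\geq|z|^2$. Moreover, $E'=-I-\mu_t(\partial_xb_{\mu_t})$.

(i) Here $E'=-I+K\cos\alpha\,|z|^2\leq-(2-(K\cos\alpha)_+)E$, so $(\mathbf{H_2})$ holds. The operator $B$ multiplies $\e^{\pm\mathrm ix}$ by $\frac K2\e^{\mp\mathrm i\alpha}$ and annihilates the other Fourier modes. Thus $\lambda_1=\min\{1-\frac K2\cos\alpha,4\}>0$ and $k_1=0$. Theorem \ref{main1} applies with $2\lambda=2-(K\cos\alpha)_+$ and $k=0$.

(ii) Here $E'=-I+2\mu_t(\sin)\mu_t(\cos)\leq-I+|z|^2\leq-E$, so $(\mathbf{H_2})$ holds again. We have $B\sin=\cos$ and $B\cos=0$, and $B$ annihilates the higher modes. Hence $-1$ is the leading eigenvalue of $L_1$, with a Jordan block of size two. Theorem \ref{main1} applies with $\lambda=k=1$.
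\end{proof}

\end{document}
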